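# Polynomial-Time Manifold Reconstruction from ε-samples in All Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a closed $k$-dimensional submanifold of $\mathbb R^d$ can be reconstructed up to ambient isotopy from any $\epsilon_0$-sample in deterministic polynomial time. Neither $\epsilon_0>0$ nor the degree of the polynomial depends on $k$ or $d$. The sample may be arbitrarily non-uniform, and the algorithm needs no input besides the sample and $k$. Earlier algorithms for general $k$ require a sampling density that grows with the dimension. The output is a $C^2$ manifold through all the sample points, described by a retraction that can be evaluated in polynomial time. All homology groups can be computed in polynomial time as well. In contrast, a geometrically faithful triangulation may need superpolynomially many simplices.

## 1 Introduction

In *manifold reconstruction*, one is handed a finite subset $S$ of an unknown closed $k$-dimensional manifold $M\subset\mathbb R^d$ and asked for a manifold that is close to $M$ and has the same topology. The standard hypothesis, due to Amenta, Bern and Eppstein [2], is that $S$ is an *$\epsilon$-sample*: each $x\in M$ has a sample point within $\epsilon$ times the distance from $x$ to the medial axis. The required density thus adapts to the shape, and any part of $M$ may be oversampled.

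Curves are well understood. Bjerkevik [7] reconstructs them from $0.66$-samples in any ambient dimension, in time quadratic in $n=|S|$. He shows that $0.72$-samples do not suffice, and raises the question of positive results for manifolds of higher dimension. Surfaces in $\mathbb R^3$ can be reconstructed from $0.06$-samples [3]. Much larger constants are now known for the restricted Delaunay triangulation [22, 26], whose definition uses the surface itself.

For general $k$, the first algorithms [9, 11] take time exponential in $d$. Giesen and Wagner [18] avoided this for the task of finding the dimension and the connected components. Boissonnat and Ghosh [8] avoided it for reconstruction, with a running time that is linear in $d$ and contains a factor $2^{O(k^2)}$. Another line of work outputs a zero set or a smooth map instead of a triangulation [10, 16].

All these reconstruction guarantees need $\epsilon$ to decrease with the dimension, and most also need some uniformity of the sample. A small $\epsilon$ is expensive. The unit $k$-sphere has $\epsilon$-samples of size $2^{O(k)}$ for fixed $\epsilon$, but needs $k^{\Omega(k)}$ points for $\epsilon=1/k$. Dimension-independent constants are known for the homotopy type [4, 24], and homology can be inferred from non-uniform samples [13]. These results go through Čech or Rips complexes, which do not have polynomial size when $k$ is unbounded.

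### 1.1 Our contributions

We ask whether a single value of $\epsilon$ and a single polynomial time bound can serve for all manifolds. Theorem 1 shows that they can. To our knowledge, this was open even for uniform samples. The reconstruction interpolates $S$, and has relative distance error $O(\epsilon^2)$ and angular error $O(\epsilon)$, with absolute constants.

We also compute the integral homology of $M$ in all degrees in polynomial time (Theorem 10). If the noise level and a lower bound on the feature size are given, both results tolerate noise up to an absolute constant fraction of that bound (Corollary 11).

Our output is a retraction onto a manifold, in the style of moving least squares and of Cheng and Chiu [10]. Proposition 12 explains this choice: no algorithm that lists the simplices of a faithful triangulation can run in polynomial time.

The main difficulty is to merge estimated tangent spaces into a slowly varying field. The usual tool is a partition of unity, whose derivative estimates lose a power of $k$. We instead find the field by convex programming, and use the unknown manifold to prove that the program is feasible. To make the program small, we index the field by a grid in dimension $m=O(\log n)$. A smoothing argument (Lemma 6) shows that the cubes of this grid can have diameter comparable to the local scale without any loss depending on $m$. Only $2^{O(m)}=n^{O(1)}$ such cubes lie near a sample point.

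Section 2 fixes notation, and Section 3 proves the main theorem. Section 4 treats homology and noise, and Section 5 gives the lower bound.

## 2 Definitions and notation

Throughout, $M\subset\mathbb R^d$ is a compact $C^2$ submanifold without boundary, not necessarily connected, of dimension $k$ with $1\le k<d$. Its *medial axis* is the set of points with more than one closest point in $M$. For $z$ outside the medial axis, $\operatorname{cl}(z)$ is the closest point. The *local feature size* $\operatorname{lfs}(x)$ is the distance from $x$ to the medial axis. It is $1$-Lipschitz, and positive on $M$. A finite set $S\subset M$ is an *$\epsilon$-sample* if $\operatorname{dist}(x,S)<\epsilon\operatorname{lfs}(x)$ for all $x\in M$.

We write $P_x$ and $N_x=I-P_x$ for the orthogonal projections onto the tangent and normal spaces at $x$, and $B(x,r)$ for a closed ball. Matrices carry the operator norm. **All constants hidden by $O(\cdot)$ are absolute.** We assume $\epsilon\le\epsilon_0$, where the absolute constant $\epsilon_0$ is chosen last.

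The input is rational, and *polynomial time* means polynomial in its bit length, with an absolute exponent. A map constructed by the algorithm is *evaluable* if its value at a rational point can be computed with error $2^{-b}$ in time polynomial in $b$ and the lengths of the input and the point. We use three standard tools.

- **Kirszbraun's theorem** [23]. A Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same Lipschitz constant.
- **The Johnson–Lindenstrauss lemma** [20], in deterministic form [14]. In polynomial time one can find $\Phi\colon S\to\mathbb Q^m$ with $m=O(\log n)$ and $\frac12|p-q|\le|\Phi(p)-\Phi(q)|\le\frac23|p-q|$ for all $p,q\in S$. By padding, we take $m$ to be a power of $4$.
- **The ellipsoid method** [19]. Suppose a convex set has a polynomial-time weak separation oracle, lies in $B(0,2^b)$ and contains a ball of radius $2^{-b}$. Then one can find a point in it, or minimize an evaluable convex function on it up to error $2^{-b}$, in time polynomial in $b$ and the size of the description.

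Our convex programs and acceptance tests have slack, so irrational data in them may be rounded to polynomially many bits.

We also use two elementary facts. The unit ball of $\mathbb R^m$ has volume at most $(18/m)^{m/2}$. Comparing volumes gives the first.

**(F1)** The grid $(t/\sqrt m)\mathbb Z^m$ has cubes of diameter $t$, and at most $(5a+5)^m$ of them meet a given ball of radius $at$.

These cubes can be listed by a search through adjacent cubes. Normalizing their centers gives, for fixed $\delta$, a *$\delta$-net* of the unit sphere of size $2^{O(m)}$, meaning a subset within distance $\delta$ of every unit vector.

**(F2)** Let $V$ be a finite subset of a subspace $E$, and suppose every unit vector of $E$ is within $1/2$ of $V$. Then every $e\in E$ with $|e|\le1$ equals $\sum a_iv_i$ with $v_i\in V$, $a_i\ge0$ and $\sum a_i\le2$.

To see this, approximate $e$ by a multiple of an element of $V$, then approximate the remainder, and so on.

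## 3 Proof that ε-samples allow reconstruction in polynomial time

**Theorem 1.** *There are an absolute constant $\epsilon_0>0$ and a deterministic polynomial-time algorithm with the following property. Given $k$, a rational $\epsilon\le\epsilon_0$ and an $\epsilon$-sample $S$ of $M$, it constructs a union $U\supset M$ of $n$ open balls and an evaluable $C^2$ retraction $\Pi$ of $U$ onto a $C^2$ submanifold $M'$ such that*

1. *$S\subset M'$;*
2. *$\Pi$ restricts to a diffeomorphism $M\to M'$, and $M'$ is ambient isotopic to $M$;*
3. *for $x\in M$, we have $|\Pi(x)-x|=O(\epsilon^2)\operatorname{lfs}(x)$, and the tangent spaces at $x$ and $\Pi(x)$ make an angle $O(\epsilon)$.*

One may always run the algorithm with $\epsilon=\epsilon_0$, so $\epsilon$ need not be known. The input $k$ is needed, since a dense sample of a closed curve winding tightly around a torus is an $\epsilon$-sample of both.

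> **Algorithm 1: Tangent-fit**
>
> 1. For each $s\in S$, estimate the normal space and a local scale $\rho_s$.
> 2. Extend $\Phi$ to a $1$-Lipschitz map $\varphi\colon\mathbb R^d\to\mathbb R^m$.
> 3. For each relevant scale $t$, solve the convex program (P1)–(P2) on a grid in $\mathbb R^m$.
> 4. Pull the solutions back by $\varphi$ and combine them into a map $G$ that vanishes on $S$.
> 5. Return $M'=\{z\in U: G(z)=0\}$ and the retraction defined by (4).

Section 3.1 covers steps 1 and 2, and Section 3.2 covers step 3. Section 3.3 covers the last two steps and proves correctness. We account for the running time along the way.

### 3.1 Basic observations about $S$ and $M$

**Lemma 2.** *Let $x,y\in M$ and $f=\operatorname{lfs}(x)$.*

1. *$|N_x(y-x)|\le|y-x|^2/(2f)$.*
2. *On $B(x,f/4)$, the map $\operatorname{cl}$ is $2$-Lipschitz and $\operatorname{lfs}\circ\operatorname{cl}\ge f/2$.*
3. *The derivative of $N$ at $x$ along a unit tangent vector has norm at most $1/f$. Moreover, $\|N_x-N_y\|\le4|x-y|/f$.*
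4. *If $v$ is tangent at $x$ and $|v|\le f/4$, then $\operatorname{dist}(x+v,M)\le12|v|^2/f$.*

*Proof.* Part 1 is Federer's inequality [15, Theorem 4.8(7), (12)].

For part 2, let $z,z'\in B(x,f/4)$ have closest points $p,p'$. These lie in $B(x,f/2)$, so their local feature size is at least $f/2$. By part 1, both $\langle z-p,p'-p\rangle$ and $\langle z'-p',p-p'\rangle$ are at most $|p-p'|^2/4$. Hence $\langle z-z',p-p'\rangle\ge|p-p'|^2/2$.

Letting $y\to x$ in part 1 bounds the second fundamental form by $1/f$, which gives the first claim of part 3. If $|x-y|\le f/4$, integrate along the image under $\operatorname{cl}$ of the segment from $x$ to $y$. Otherwise use $\|N_x-N_y\|\le1$.

For part 4, let $p=\operatorname{cl}(x+v)$, so $|p-x|\le2|v|$. Then $x+v-p=N_p(x-p)+(N_p-N_x)v$. The two terms have norm at most $4|v|^2/f$ and $8|v|^2/f$. ∎

The next two lemmas are proved in Appendix A. The first grows a ball around $s$ until the sample points in it surround $s$ in $k$ dimensions.

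**Lemma 3.** *In polynomial time one can compute, for each $s\in S$, a rational $r_s>0$ and a rational symmetric matrix $Q_s$ such that*

1. *$r_s\le400\epsilon\operatorname{lfs}(s)$;*
2. *$|x-s|\le r_s$ whenever $s$ is a closest sample point to $x\in M$;*
3. *$\|Q_s-N_s\|=O(\epsilon)$.*

The second is a smooth variant of the constructive forms of Kirszbraun's theorem in [5, 6].

**Lemma 4.** *Given a rational $c>0$ and an evaluable $c$-Lipschitz map from $S$ to a Euclidean space, one can construct an evaluable $C^2$ extension to $\mathbb R^d$ that is $\frac32c$-Lipschitz.*

The numbers $r_s$ can vary wildly between nearby sample points. Like Funke and Ramos [17], we pass to a Lipschitz majorant. Put
$$\alpha=800\epsilon,\qquad \rho_s=\max_{p\in S}\bigl(2r_p-\alpha|p-s|\bigr),\qquad B_s=B(s,5\rho_s).$$
The map $s\mapsto\rho_s$ is $\alpha$-Lipschitz. Let $\rho\colon\mathbb R^d\to\mathbb R$ be its extension from Lemma 4.

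**Lemma 5.**

1. *$\rho_s\le\alpha\operatorname{lfs}(s)$, and the balls $B(s,\rho_s/2)$ cover $M$.*
2. *$0.9\rho_s\le\rho\le1.1\rho_s$ on $B_s$.*
3. *For $x,y\in M\cap B_s$, we have $\|N_x-N_s\|=O(\epsilon)$ and $|N_s(y-x)|=O(\epsilon)|y-x|$.*

*Proof.* We have $2r_p\le\alpha\operatorname{lfs}(p)\le\alpha\operatorname{lfs}(s)+\alpha|p-s|$ and $\rho_s\ge2r_s$. With Lemma 3, this gives part 1. Part 2 holds because $\rho$ is $O(\epsilon)$-Lipschitz. Part 3 follows from part 1 and Lemma 2. ∎

Lemma 4 extends $\Phi$ to an evaluable $1$-Lipschitz $C^2$ map $\varphi\colon\mathbb R^d\to\mathbb R^m$. Kirszbraun's theorem gives a $2$-Lipschitz map $\psi\colon\mathbb R^m\to\mathbb R^d$ with $\psi(\varphi(s))=s$ on $S$. Put $\kappa=\operatorname{cl}\circ\psi$ wherever this is defined. The maps $\psi$ and $\kappa$ appear only in the analysis. For every $s\in S$,
$$|\kappa(y)-s|\le2|\psi(y)-s|\le4|y-\varphi(s)|.\tag{1}$$

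### 3.2 Fitting a field of tangent spaces

Let $q$ be a cube of the grid $h\mathbb Z^m$ and $y$ a vertex of $q$. The neighbors of $y$ in $q$ are the points $y+\sigma_ihe_i$, for signs $\sigma_i=\pm1$. For a map $A$ defined on the vertices, define the *discrete derivative*
$$D^qA(y)\,v=\sum_{i=1}^m v_i\,\frac{A(y+\sigma_ihe_i)-A(y)}{\sigma_ih},\qquad v\in\mathbb R^m .$$
The discrete derivative of a $1$-Lipschitz map can have norm $\sqrt m$, as $A(y)=|y|$ shows at the origin. Smoothing on the scale of a single cube removes this loss.

**Lemma 6.** *Let $H$ be a locally Lipschitz map from $\mathbb R^m$ to a finite-dimensional normed space, with derivative of at most polynomial growth. Let $\xi\in\mathbb R^m$ be random with density $p(\xi)=(2h)^{-m}\exp(-\sum_i|\xi_i|/h)$, and put $\bar H(y)=\mathbb E\,H(y+\xi)$. Then for every cube $q$, vertex $y$ of $q$ and $v\in\mathbb R^m$,*
$$\|D^q\bar H(y)\,v\|\le3|v|\;\mathbb E\,\|DH(y+\xi)\|.$$

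*Proof.* A change of variables shows that the $i$th difference quotient is
$$\int_0^1\partial_i\bar H(y+\theta\sigma_ihe_i)\,d\theta=\mathbb E\bigl[w_i(\xi)\,\partial_iH(y+\xi)\bigr],\qquad w_i(\xi)=\int_0^1\frac{p(\xi-\theta\sigma_ihe_i)}{p(\xi)}\,d\theta .$$
Here $0<w_i\le\exp(1)<3$. Therefore
$$D^q\bar H(y)\,v=\mathbb E\bigl[DH(y+\xi)\,(w_1v_1,\dots,w_mv_m)\bigr],$$
and the vector $(w_1v_1,\dots,w_mv_m)$ always has length at most $3|v|$. ∎

Let $\mathcal A$ be the vector space of affine maps $A\colon\mathbb R^d\to\mathbb R^d$ whose linear part $L$ is symmetric. For $s\in S$, give it the norm
$$\|A\|_s=\|L\|+|A(s)|/\rho_s .$$
Then $|A(z)|\le5\rho_s\|A\|_s$ for $z\in B_s$. We encode the affine tangent space at $x\in M$ by $A_x(z)=N_x(z-x)$. The estimate $\hat A_s(z)=Q_s(z-s)$ satisfies $\|\hat A_s-A_s\|_s=O(\epsilon)$.

For $t=2^j$ with $j\in\mathbb Z$, let $S_t=\{s\in S:t/4\le\rho_s\le4t\}$. At most $5n$ of these sets are nonempty. Fix one of them, and consider the grid of mesh $h=t/\sqrt m$. Call a cube *near* $s\in S_t$ if it meets $B(\varphi(s),21t)$. Let $V$ be a $\frac12$-net of the unit sphere of $\mathbb R^m$.

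The program has an unknown $A(y)\in\mathcal A$ for each vertex $y$ of a cube near some point of $S_t$. For all $s\in S_t$, cubes $q$ near $s$, vertices $y$ of $q$ and $v\in V$, we require
$$\|A(y)-\hat A_s\|_s\le K\epsilon,\tag{P1}$$
$$\|D^qA(y)\,v\|_s\le K\epsilon/t.\tag{P2}$$

**Proposition 7.** *If $K$ is a large enough absolute constant, then (P1)–(P2) has a solution, and one can be found in polynomial time.*

*Proof.* Each $s'\in S_t$ has $\operatorname{lfs}(s')\ge t/(4\alpha)$. So $\psi$ maps the ball $B(\varphi(s'),t/(32\alpha))$ into $B(s',\operatorname{lfs}(s')/4)$. By Lemma 2, $\kappa$ is defined and $4$-Lipschitz on the former ball, and $\operatorname{lfs}\circ\kappa\ge t/(8\alpha)$ there. Define
$$\chi(y)=\max\Bigl(0,\,1-\frac{64\alpha}{t}\operatorname{dist}(y,\varphi(S_t))\Bigr),\qquad H(y)=\chi(y)\,A_{\kappa(y)},$$
with $H=0$ where $\chi=0$. Then $H\colon\mathbb R^m\to\mathcal A$ is locally Lipschitz.

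Fix $s\in S_t$ and write $\ell(y)=1+|y-\varphi(s)|/t$. For $x\in M$ we have $\|A_x\|_s\le1+|x-s|/\rho_s$. The derivative of $x\mapsto A_x$ along a unit tangent vector $u$ is the map $z\mapsto(\partial_uN)(z-x)$, because $N_xu=0$. Its norm is at most $(1+|x-s|/\rho_s)/\operatorname{lfs}(x)$.

For $x=\kappa(y)$, inequality (1) gives $1+|x-s|/\rho_s=O(\ell(y))$. Since $\chi$ is $O(\epsilon/t)$-Lipschitz, the local Lipschitz constant of $H$ at $y$ in the norm $\|\cdot\|_s$ is $O(\epsilon\ell(y)/t)$. As $H(\varphi(s))=A_s$, integration gives
$$\|H(y)-A_s\|_s=O(\epsilon\,\ell(y)^2)\qquad\text{for all }y\in\mathbb R^m .$$

In Lemma 6 we have $\mathbb E|\xi|^2=2mh^2=2t^2$. If $y$ is a vertex of a cube $q$ near $s$, then $|y-\varphi(s)|\le22t$, so $\mathbb E\,\ell(y+\xi)^2=O(1)$. Hence, for all unit vectors $v$,
$$\|\bar H(y)-\hat A_s\|_s=O(\epsilon),\qquad\|D^q\bar H(y)\,v\|_s=O(\epsilon/t).$$
The map $\bar H$ does not depend on $s$. So for large $K$, the choice $A=\bar H$ satisfies all the constraints with $K/2$ in place of $K$.

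By (F1), there are at most $nd^2\,2^{O(m)}$ scalar unknowns and constraints, which is polynomial. The constraints are convex, and weak separation for them is an eigenvalue computation. Constraint (P1) bounds the feasible set, and the slack $K/2$ gives a ball inside it. Both radii have polynomial bit length, so the ellipsoid method applies. ∎

We extend the solution to a $C^2$ map. Let $b_1(u)=\max(0,1-|u|)$, and let $b_3=b_1*b_1$ be the cubic B-spline. Set $A=0$ at unused vertices, and define
$$\Lambda_t(y)=\sum_{y'\in h\mathbb Z^m}A(y')\prod_{i=1}^m b_3\Bigl(\frac{y_i-y'_i}{h}\Bigr).$$
At most $4^m$ terms are nonzero at any point, so $\Lambda_t$ is evaluable.

**Lemma 8.** *For $s\in S_t$ and $y\in B(\varphi(s),20t)$, we have $\|\Lambda_t(y)-A_s\|_s=O(\epsilon)$ and $\|D\Lambda_t(y)\|_s=O(\epsilon/t)$.*

*Proof.* Let $\tilde A$ be given by the same formula with $b_1$ in place of $b_3$. On a cube $q$, it is the multilinear interpolant $\sum_{y'}\omega_{y'}(y)A(y')$, where the weights $\omega_{y'}$ are nonnegative and sum to one. Each partial derivative of $\tilde A$ is also multilinear on $q$, and its values at the vertices are the difference quotients. Thus
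$$D\tilde A(y)=\sum_{y'}\omega_{y'}(y)\,D^qA(y').$$
By (P1), (P2) and (F2), the two bounds hold for $\tilde A$ almost everywhere on $B(\varphi(s),21t)$. Finally, $\Lambda_t$ is an average of translates of $\tilde A$ by vectors in $[-h,h]^m$, and these vectors have length at most $t$. ∎

### 3.3 The zero set is the correct manifold

**Proposition 9.** *On $\bigcup_sB_s$, one can construct evaluable $C^2$ maps $G$ and $N$ such that $N(z)$ is an orthogonal projection, $G(z)$ lies in its range, and $G=0$ on $S$. Moreover, on each $B_s$,*
$$\|N-N_s\|=O(\epsilon),\qquad\|DN\|=O(\epsilon/\rho_s),\qquad\|DG-N_s\|=O(\epsilon).\tag{2}$$

*Proof.* Fix a nondecreasing piecewise polynomial $C^2$ function $\theta$ that is $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. The functions $\beta_t(r)=\theta(r/t)-\theta(r/(2t))$, for $t=2^j$, form a partition of unity on $(0,\infty)$, and $\beta_t$ is supported in $[t/2,2t]$. Define
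$$\Lambda(z)=\sum_t\beta_t(\rho(z))\,\Lambda_t(\varphi(z))\in\mathcal A .$$
By Lemma 5, at most three values of $t$ contribute on $B_s$. For each of them, $s\in S_t$ and $\varphi(B_s)\subset B(\varphi(s),20t)$. Since $\rho$ is $O(\epsilon)$-Lipschitz, Lemma 8 gives
$$\|\Lambda-A_s\|_s=O(\epsilon),\qquad\|D\Lambda\|_s=O(\epsilon/\rho_s)\qquad\text{on }B_s.\tag{3}$$

Let $L(z)$ be the linear part of $\Lambda(z)$, and let $F_0(z)=\Lambda(z)(z)$. Then $DF_0(z)v=L(z)v+(D\Lambda(z)v)(z)$. By (3), we get $\|DF_0-N_s\|=O(\epsilon)$ on $B_s$ and $|F_0(s)|=O(\epsilon\rho_s)$.

The restriction of $F_0$ to $S$ is $O(\epsilon)$-Lipschitz. For a pair $s,s'$ with $s'\in B_s$, this follows from the bound on $DF_0$ and Lemma 5(3). If $s'\notin B_s$, then $\rho_s$ and $\rho_{s'}$ are both at most $|s-s'|$, and the bounds on $|F_0(s)|$ and $|F_0(s')|$ suffice.

Let $J$ be the extension of this restriction given by Lemma 4, and put $F=F_0-J$. Then $F=0$ on $S$. On $B_s$ we have $\|DF-N_s\|=O(\epsilon)$, and hence $|F|=O(\rho_s)$.

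By (3), every eigenvalue of $L(z)$ is within $O(\epsilon)$ of $0$ or $1$. Let
$$N(z)=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta I-L(z))^{-1}\,d\zeta$$
be the projection onto the eigenspaces with eigenvalue near $1$. The spectral gap makes $N$ evaluable and $C^2$. The resolvent has norm $O(1)$ on the contour, so (3) gives the first two bounds in (2). Set $G=NF$. The third bound follows from $DG=N\,DF+(DN)F$. ∎

*Proof of Theorem 1.* Let $U_s$ be the interior of $B(s,2\rho_s)$, and let $U=\bigcup_sU_s$. By Lemma 5, $M\subset U$. Put $M'=\{z\in U:G(z)=0\}$. Then $S\subset M'$.

**The retraction.** For $z\in U_s$ and $w\in B_s$, let
$$\Theta_z(w)=z+N(z)\bigl(w-z-G(w)\bigr).\tag{4}$$
By (2), $G(w)=N_s(w-s)+O(\epsilon\rho_s)$, and therefore
$$\Theta_z(w)=s+P_s(z-s)+O(\epsilon\rho_s),\qquad\|D_w\Theta\|=O(\epsilon),\qquad\|D_z\Theta-P_s\|=O(\epsilon).$$
So $\Theta_z$ is a contraction of $B_s$. Let $\Pi(z)$ be its fixed point.

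This point does not depend on $s$. Indeed, if also $z\in U_{s'}$, then $\rho_{s'}\le\frac54\rho_s$ by Lemma 5. The fixed point in $B_{s'}$ is within $(2+O(\epsilon))\rho_{s'}$ of $z$, so it lies in $B_s$.

The map $\Pi$ is evaluable by iterating (4), and it is $C^2$ by the implicit function theorem. On $U_s$,
$$\Pi(z)=s+P_s(z-s)+O(\epsilon\rho_s),\qquad\|D\Pi-P_s\|=O(\epsilon).\tag{5}$$

Let $w=\Pi(z)$. By (5) and Lemma 2(4),
$$\operatorname{dist}(w,M)=O(\epsilon\rho(w)),\tag{6}$$
so $w\in U$ by Lemma 5. Applying $N(z)$ to the fixed point equation gives $N(z)G(w)=0$. Since $G(w)$ lies in the range of $N(w)$ and $\|N(z)-N(w)\|<1$, we get $G(w)=0$. Conversely, $G(z)=0$ implies $\Pi(z)=z$. Hence $\Pi$ is a retraction of $U$ onto $M'$.

**The isotopy.** For $x\in M$, let $g(x)=\Pi(x)-x$. By (5) and Lemma 5,
$$|g(x)|=O(\epsilon\rho(x))=O(\epsilon^2)\operatorname{lfs}(x).\tag{7}$$
We claim that $g$ is $O(\epsilon)$-Lipschitz. Let $x,y\in M$, and choose $s$ with $|x-s|\le\rho_s/2$. If $y\in U_s$, then (5) and Lemma 5(3) give
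$$|g(y)-g(x)|\le|N_s(y-x)|+O(\epsilon)|y-x|=O(\epsilon)|y-x|.$$
Otherwise $\rho(x)$ and $\rho(y)$ are both $O(|x-y|)$, and (7) gives the claim.

It follows that $x\mapsto x+ag(x)$ is an embedding of $M$ for every $a\in[0,1]$. By the isotopy extension theorem, $\Pi(M)$ is ambient isotopic to $M$. The Lipschitz bound on $g$ also gives the bound on the angle between tangent spaces.

**There are no other zeros.** It remains to show $M'\subset\Pi(M)$. Let $w\in M'$. By (6) and Lemma 5, there are $x_0\in M$ and $s\in S$ with $|x_0-s|\le\rho_s/2$ and $|w-x_0|=O(\epsilon\rho_s)$.

The map $\operatorname{cl}$ sends $B(x_0,\rho_s/4)$ continuously into $B(s,\rho_s)$. By (7), the map $z\mapsto w-g(\operatorname{cl}(z))$ therefore sends $B(x_0,\rho_s/4)$ into itself. Brouwer's theorem gives a fixed point $z$. With $x=\operatorname{cl}(z)$, the vector
$$v=w-\Pi(x)=z-x$$
is normal to $M$ at $x$. Both $w$ and $\Pi(x)$ are zeros of $G$ in the convex set $B_s$, on which $\|DG-N_x\|=O(\epsilon)$. Hence $|v|=|N_xv|=O(\epsilon)|v|$. So $v=0$ and $w=\Pi(x)$. ∎

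## 4 Homology and noisy samples

The grids in $\mathbb R^m$ also carry the homology of $M$. Digitization was used for a related purpose by Choudhary, Kerber and Raghvendra [12]. Here we need a size bound that is singly exponential in $m$.

**Theorem 10.** *Given $k$ and an $\epsilon_0$-sample of $M$, all the groups $H_j(M;\mathbb Z)$ can be computed in deterministic polynomial time.*

*Proof.* Let $t_s$ be the power of two in $(\rho_s/2,\rho_s]$. Let $X_a$ be the union, over all $s\in S$, of the cubes of $(t_s/\sqrt m)\mathbb Z^m$ that meet $B(\varphi(s),at_s)$. By Lemma 5, $\varphi(M)\subset X_1$, and $\kappa$ is defined and continuous on $X_8$.

For $x\in M$, choose $s$ with $|x-s|\le t_s$. The segment from $x$ to $\psi(\varphi(x))$ lies in $B(s,2t_s)$. Applying $\operatorname{cl}$ to these segments shows that $\kappa\circ\varphi$ is homotopic to the identity of $M$.

Each $y\in X_1$ lies in some $B(\varphi(s),2t_s)$. By (1), the segment from $y$ to $\varphi(\kappa(y))$ lies in $B(\varphi(s),8t_s)\subset X_8$. So the inclusion $X_1\to X_8$ is homotopic to $\varphi\circ\kappa$.

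Thus $H_j(X_1)\to H_j(X_8)$ is the composite of a surjection onto $H_j(M)$ and an injection from $H_j(M)$. Its image is isomorphic to $H_j(M)$.

To compute this image, we need a common cell structure. All our cubes are dyadic, since $m$ is a power of $4$. Let $\mathcal D$ consist of the cubes used in $X_8$, their proper ancestors up to the largest size used, and all children of those ancestors. There are polynomially many sizes, so $\mathcal D$ has polynomial size by (F1).

For $y\in\bigcup\mathcal D$, take a smallest cube of $\mathcal D$ containing $y$, and let $C(y)$ be its relatively open face containing $y$. No point of $C(y)$ lies in a smaller cube of $\mathcal D$. Otherwise, the ancestor of that cube of the original size would contain all of $C(y)$, and one of its children, which belongs to $\mathcal D$, would contain $y$. So the boxes $C(y)$ partition $\bigcup\mathcal D$.

Since the grids are nested, every closed face of a cube of $\mathcal D$ is a union of these boxes. They therefore form a regular cell complex with at most $3^m|\mathcal D|$ cells, in which $X_1$ and $X_8$ are subcomplexes. The incidence numbers can be read off from the coordinates. The image in homology is then found in polynomial time using Hermite and Smith normal forms [21]. ∎

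All our proofs remain valid if $\operatorname{lfs}$ is replaced everywhere, including in the sampling condition, by a positive constant that bounds it from below on $M$. This lets us handle noise by an interpolation idea of Aamari and Levrard [1].

**Corollary 11.** *There is an absolute constant $c>0$ with the following property. Suppose we are given $k$, positive rationals $\tau\le\min_M\operatorname{lfs}$ and $\delta\le c\tau$, and a finite set $S\subset\mathbb Q^d$ at Hausdorff distance at most $\delta$ from $M$. Then in polynomial time one can compute the homology of $M$ and an evaluable retraction onto a $C^2$ manifold that is ambient isotopic to $M$ and at Hausdorff distance $O(\delta)$ from it.*

*Proof.* Choose a rational $r$ between $C\sqrt{\delta\tau}$ and $2C\sqrt{\delta\tau}$, for a large absolute constant $C$. Let $S'$ be a maximal $r$-separated subset of $S$, and define
$$\Psi(z)=z+\sum_{s\in S'}(s-\operatorname{cl}(s))\,\max\bigl(0,\,1-9|z-\operatorname{cl}(s)|^2/r^2\bigr)^3 .$$
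At most one term is nonzero at each point. So $|\Psi(z)-z|\le\delta$, and for large $C$ we have $\|D\Psi-I\|\le0.1$ and $\|D^2\Psi\|\le0.1/\tau$. Thus $\Psi(M)$ is ambient isotopic to $M$ and contains $S'$.

By [15, Theorem 4.19], if $\Psi$, $\Psi^{-1}$ and $D\Psi$ have Lipschitz constants $a_1,a_2,a_3$, then the local feature size of $\Psi(M)$ is at least $a_2^{-2}(a_1/\tau+a_3)^{-1}$. Here this exceeds $\tau/2$.

Every point of $\Psi(M)$ is at distance less than $2r$ from $S'$. Apply Theorems 1 and 10 to $S'$, with the constant $\tau/2$ in place of $\operatorname{lfs}$ and with $\epsilon=4r/\tau$. For small $c$ we have $\epsilon\le\epsilon_0$, and the error is $O(\epsilon^2\tau)=O(\delta)$. ∎

## 5 Counterexample to polynomial-time triangulation

A volume comparison shows that the retraction in Theorem 1 cannot be replaced by a list of simplices.

**Proposition 12.** *Fix $\epsilon>0$, and let $M$ be the unit sphere in $\mathbb R^{k+1}$. Then $M$ has a rational $\epsilon$-sample of total bit length $2^{O(k)}$. If $X$ is a finite geometric simplicial complex within distance $1/2$ of $M$, and $\operatorname{cl}\colon X\to M$ is a homotopy equivalence, then $X$ has at least $(\sqrt k/9)^k$ simplices of dimension $k$.*

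*Proof.* Here $\operatorname{lfs}=1$. A maximal $\epsilon/2$-separated subset of $M$ has at most $(1+4/\epsilon)^{k+1}$ points. Using stereographic projection, move each by less than $\epsilon/2$ to a rational point of $M$ with $k^{O(1)}$ bits. This gives the sample.

Some $k$-cycle of $X$ maps to the fundamental class, so the $k$-simplices of $X$ map onto $M$. The map $\operatorname{cl}(z)=z/|z|$ is $2$-Lipschitz on $X$. The volume of $M$ is at least that of the unit $k$-ball, and hence at least $(2/\sqrt k)^k$. So the $k$-simplices have total volume at least $k^{-k/2}$.

Their edges have length at most $3$, so each has volume at most $3^k/k!$. Their number is therefore at least $k!/(3\sqrt k)^k\ge(\sqrt k/9)^k$. ∎

In terms of the sample size, this lower bound is $n^{\Omega(\log\log n)}$.

## 6 Discussion

We have not optimized $\epsilon_0$ or the exponent in the running time. Our $\epsilon_0$ is far below the value $0.66$ known for curves, and the algorithm is not practical as it stands. The counterexample in [7] rules out the value $0.72$. How close to it a polynomial-time algorithm can get in all dimensions is open.

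We have controlled the position and the tangent spaces of $M'$, but not its curvature. An absolute lower bound on the ratio between the local feature sizes of $M'$ and $M$ would make $S$ an $O(\epsilon)$-sample of the output. Finally, Proposition 12 concerns simplices only. We do not know whether a cell decomposition of $M$ with polynomially many cells of more general shape can always be found in polynomial time.

## References

1. E. Aamari, C. Levrard. Stability and minimax optimality of tangential Delaunay complexes for manifold reconstruction. *Discrete Comput. Geom.* 59, 2018.
2. N. Amenta, M. Bern, D. Eppstein. The crust and the β-skeleton: combinatorial curve reconstruction. *Graph. Models Image Process.* 60, 1998.
3. N. Amenta, S. Choi, T. K. Dey, N. Leekha. A simple algorithm for homeomorphic surface reconstruction. *SoCG*, 2000.
4. D. Attali, H. Dal Poz Kouřimská, C. Fillmore, I. Ghosh, A. Lieutier, E. Stephenson, M. Wintraecken. Tight bounds for the learning of homotopy à la Niyogi, Smale, and Weinberger for subsets of Euclidean spaces and of Riemannian manifolds. *SoCG*, 2024.
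5. D. Azagra, E. Le Gruyer, C. Mudarra. Kirszbraun's theorem via an explicit formula. *Canad. Math. Bull.* 64, 2021.
6. H. H. Bauschke, X. Wang. Firmly nonexpansive and Kirszbraun–Valentine extensions: a constructive approach via monotone operator theory. *Contemp. Math.* 513, 2010.
7. H. B. Bjerkevik. Tighter bounds for reconstruction from ε-samples. *SoCG*, 2022.
8. J.-D. Boissonnat, A. Ghosh. Manifold reconstruction using tangential Delaunay complexes. *Discrete Comput. Geom.* 51, 2014.
9. J.-D. Boissonnat, L. J. Guibas, S. Y. Oudot. Manifold reconstruction in arbitrary dimensions using witness complexes. *Discrete Comput. Geom.* 42, 2009.
10. S.-W. Cheng, M.-K. Chiu. Implicit manifold reconstruction. arXiv:1904.03764.
11. S.-W. Cheng, T. K. Dey, E. A. Ramos. Manifold reconstruction from point samples. *SODA*, 2005.
12. A. Choudhary, M. Kerber, S. Raghvendra. Improved topological approximations by digitization. arXiv:1812.04966.
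13. T. K. Dey, Z. Dong, Y. Wang. Parameter-free topology inference and sparsification for data on manifolds. arXiv:1505.06462.
14. L. Engebretsen, P. Indyk, R. O'Donnell. Derandomized dimensionality reduction with applications. *SODA*, 2002.
15. H. Federer. Curvature measures. *Trans. Amer. Math. Soc.* 93, 1959.
16. C. Fefferman, S. Ivanov, Y. Kurylev, M. Lassas, H. Narayanan. Reconstruction and interpolation of manifolds I: the geometric Whitney problem. *Found. Comput. Math.* 20, 2020.
17. S. Funke, E. A. Ramos. Smooth-surface reconstruction in near-linear time. *SODA*, 2002.
18. J. Giesen, U. Wagner. Shape dimension and intrinsic metric from samples of manifolds. *Discrete Comput. Geom.* 32, 2004.
19. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
20. W. B. Johnson, J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26, 1984.
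21. R. Kannan, A. Bachem. Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. *SIAM J. Comput.* 8, 1979.
22. M. Khoury. Improved sampling bounds for restricted Delaunay triangulations via sphere sections. arXiv:2612.03191.
23. M. D. Kirszbraun. Über die zusammenziehende und Lipschitzsche Transformationen. *Fund. Math.* 22, 1934.
24. P. Niyogi, S. Smale, S. Weinberger. Finding the homology of submanifolds with high confidence from random samples. *Discrete Comput. Geom.* 39, 2008.
25. E. Pernecká, R. J. Smith. The metric approximation property and Lipschitz-free spaces over subsets of $\mathbb R^N$. arXiv:1501.07036.
26. J. R. Shewchuk. Better sampling bounds for restricted Delaunay triangulations and a star-shaped property for restricted Voronoi cells. arXiv:2603.19826.

*Further credit.* Smoothing followed by multilinear interpolation, as in Section 3.2, is used in the theory of Lipschitz-free spaces [25]. The point of Lemma 6 is its dimension-free bound on a coarse grid. Equations of the form $N(z)F(z)=0$, with $N$ a spectral projection, appear in [10].

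## A Technical proofs

### A.1 Proof of Lemma 3

Fix $s\in S$. Write $f=\operatorname{lfs}(s)$, $P=P_s$, $N=N_s$ and $\eta=200\epsilon$, and let $T$ be the range of $P$. For $r>0$, let
$$D(r)=\Bigl\{\frac{p-s}{|p-s|}: p\in S,\ 0<|p-s|\le r\Bigr\}.$$

**Claim.** *If $r\le2\eta f$, then $|Nu|\le\eta$ for all $u\in D(r)$. If also $r\ge\eta f$, then every unit vector of $T$ is within $0.1$ of $D(r)$.*

*Proof.* The first statement is Lemma 2(1). For the second, take a unit vector $e\in T$, and put $v=re/2$ and $x=\operatorname{cl}(s+v)$. Lemma 2(4) gives $|x-s-v|\le12\eta|v|$. Since $\operatorname{lfs}(x)\le2f$, some $p\in S$ has $|p-x|<2\epsilon f\le|v|/50$. For small $\epsilon$, we get $|p-s-v|\le|v|/25$. So $0<|p-s|\le r$, and the direction of $p-s$ is within $2/25$ of $e$. ∎

In the second case of the claim, the balls of radius $0.2$ around $P(D(r))$ cover the shell $0.9\le|z|\le1.1$ in $T$. Hence $n\cdot0.2^k\ge1.1^k-0.9^k\ge0.2$, that is, $n\ge5^{k-1}$. So nets of size $2^{O(k)}$ have polynomial size.

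**The test.** Given $D=D(r)$, perform the following steps. Reject if the ellipsoid method does not find a solution within its polynomial time bound, or if any other step fails.

1. Find a symmetric $X$ with $0\preceq X\preceq I$, $\operatorname{tr}X\le k+1$, and $|Xu-u|\le2\eta$ for all $u\in D$. Choose a threshold in $[\frac13,\frac12]$ at distance $\Omega(1/d)$ from the spectrum of $X$. Let $E$ be spanned by the eigenvectors above it. Then $\dim E\le3(k+1)$, and each $u\in D$ is within $4\eta$ of $E$.
2. Find a symmetric $Y$ with $\|Y\|\le2$ and $|Yu-u|\le2\eta$ for all $u\in D$, such that $Ye$ is within $3\eta$ of $2\operatorname{conv}(D\cup\{0\})$ for all $e$ in a $\frac12$-net of the unit sphere of $E$.
3. Let $Z=YP_E$, where $P_E$ is the projection onto $E$. Check that $k$ singular values of $Z$ exceed $\frac23$ and the others are below $\frac13$. Let $W$ be spanned by the $k$ leading left singular vectors.
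4. Accept if each $u\in D$ is within $70\eta$ of $W$, and each point of a $0.1$-net of the unit sphere of $W$ is within $0.2$ of $D$.

**The test accepts if $\eta f\le r\le2\eta f$.** By the claim and (F2), every vector of $T$ of length at most one has the form
$$\sum a_iPu_i,\qquad u_i\in D,\quad a_i\ge0,\quad\sum a_i\le2.\tag{8}$$
The matrix $(1-\gamma)P+\gamma I/2$, with $\gamma=\frac12\min(\eta,1/d)$, satisfies the constraints of step 1 with slack. By (8), $P$ satisfies those of step 2 with slack. So both steps succeed.

For the solutions found, (8) gives $\|(Y-I)P\|\le10\eta$ and $\|(I-P_E)P\|\le10\eta$. We also have $|NYe|\le5\eta$ on the net, so $\|NYP_E\|\le10\eta$. Since $Y$ is symmetric and
$$Z-P=NYP_E+P(Y-I)P_E+P(P_E-I),$$
we get $\|Z-P\|\le30\eta$. So step 3 succeeds, and the $(k+1)$st singular value of $Z$ is at most $30\eta$.

Each $u\in D$ has $|u-Zu|\le31\eta$, so it is within $61\eta$ of $W$. Each unit vector of $W$ equals $Zv$ for some $v$ with $|v|\le2$. It is therefore within $60\eta$ of $T$, and within $0.1+120\eta$ of $D$. So step 4 accepts.

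**Acceptance at any $r\le2\eta f$ gives correct data.** Every unit vector $e\in W$ is then within $0.3$ of $D$. Applying (F2) to $P_W(D)$ gives $|Ne|\le2(70\eta+\eta)$. Since $\dim W=\dim T$, it follows that $\|P_W-P\|\le142\eta$.

Suppose $s$ is a closest sample point to $x\in M\setminus\{s\}$. Then $|x-s|\le2\epsilon f$, so the direction $e$ of $x-s$ is within $O(\epsilon)$ of $W$. Hence some $u\in D$ has $\langle u,e\rangle\ge\frac12$. Let $p=s+au$ be the corresponding sample point, where $0<a\le r$. From $|x-p|\ge|x-s|$ we get
$$a^2\ge2a\langle u,x-s\rangle\ge a|x-s|.$$
So $|x-s|\le r$.

**The search.** Run the test for successive powers of two, starting just below the distance from $s$ to its nearest neighbor. Let $r_s$ be the first accepted value, and let $Q_s$ be a rational symmetric matrix within $\epsilon$ of $I-P_W$. The interval $[\eta f,2\eta f]$ contains a power of two, so $r_s\le2\eta f=400\epsilon f$. This proves the three assertions.

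The set $D(r)$ is constant for $r\ge\operatorname{diam}S$, so $r_s\le2\operatorname{diam}S$. The number of tests is therefore polynomial. ∎

### A.2 Proof of Lemma 4

By scaling, assume $c=1$. Write the map as $x_i\mapsto y_i$. For a probability vector $\lambda\in\mathbb R^n$, put $X=\sum\lambda_ix_i$ and $Y=\sum\lambda_iy_i$, and define
$$\begin{aligned}E_z(\lambda)&=\tfrac12\sum_{i,j}\lambda_i\lambda_j\bigl(|x_i-x_j|^2-|y_i-y_j|^2\bigr)+2|X-z|^2\\&=\sum_i\lambda_i\bigl(|x_i|^2-|y_i|^2\bigr)+|X|^2+|Y|^2-4\langle X,z\rangle+2|z|^2 .\end{aligned}$$
The first line shows that $E_z\ge0$, and the second that $E_z$ is convex. For $\mu\ge0$, let $E_z^\mu=E_z+\mu\sum\lambda_i\log\lambda_i$. If $\lambda$ minimizes $E_z^\mu$, then the quadratic terms give
$$E^\mu_z(\lambda')-E_z^\mu(\lambda)\ge|X'-X|^2+|Y'-Y|^2\qquad\text{for all }\lambda'.\tag{9}$$

Fix $\mu>0$. The minimizer lies in the relative interior of the simplex, where the Hessian is positive definite. So it depends smoothly on $z$, and defines a smooth map $z\mapsto Y(z)$. By (9), an approximate minimizer gives an approximation of $Y(z)$, so this map is evaluable.

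Add (9) for two points $z,z'$ and their minimizers. This gives
$$|Y'-Y|^2\le2\langle X'-X,z'-z\rangle-|X'-X|^2\le|z'-z|^2 .$$
So $Y$ is $1$-Lipschitz.

For $z=x_i$, the $i$th vertex of the simplex minimizes $E_z$, with value $0$. The minimizer $\lambda$ of $E^\mu_z$ therefore has $E_z(\lambda)\le\mu\log n$. Inequality (9), applied to $E_z^0$, now gives $|Y(x_i)-y_i|^2\le\mu\log n$.

Let $\delta>0$ be a rational lower bound on the distances between the $x_i$. Choose $\mu$ with $\mu\log n\le(\delta/36)^2$. Both can have polynomial bit length. The map
$$z\mapsto Y(z)+\sum_i\bigl(y_i-Y(x_i)\bigr)\max\bigl(0,\,1-9|z-x_i|^2/\delta^2\bigr)^3$$
is evaluable and $C^2$, and it sends each $x_i$ to $y_i$. The correction terms have disjoint supports and derivatives of norm at most $(\delta/36)(18/\delta)=\frac12$. So the map is $\frac32$-Lipschitz. ∎
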